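\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fs}{\mathfrak s}
\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\ch}{\operatorname{ch}}

\begin{document}

\baselineskip=15pt

\title[Singular foliations of slope zero]{Algebraic leaves and holonomy of singular foliations of slope zero}
\author{Claude}
\date{Autonomous unpublished manuscript}


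\begin{abstract}
We prove that a singular foliation with stable tangent sheaf of slope zero on a projective manifold has algebraic leaves, unless its tangent sheaf is flat. This establishes a conjecture of Pereira and Touzet with no restriction on the singularities, the rank or the holonomy.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A holomorphic foliation on a normal complex projective variety $X$ of dimension $n$ is a saturated subsheaf $\cF\subset TX$ closed under the Lie bracket (see Definition \ref{def}). It is allowed to be singular, meaning that $\cF$ need not be a subbundle. The foliation has {\it algebraic leaves} if its general leaf is open in its Zariski closure. Given an ample divisor $H$, we say that $\cF$ has {\it slope zero} if $c_1(\cF)\cdot H^{n-1}=0$.

When $\cF$ is stable of positive slope, its leaves are algebraic \cite{BM, Bo, CP}. Slope zero is the limiting case, and there this conclusion can fail, as irrational linear flows on abelian varieties show. Pereira and Touzet conjectured that the second Chern class rules out such behavior: {\it a foliation on a projective manifold whose tangent bundle is stable, with $c_1=0$ and $c_2\neq 0$, has algebraic leaves} (see \cite[Remark 6.5]{PT} and the introductions of \cite{Dr, HP}). Special cases of this statement are the main step in the extension of the Beauville--Bogomolov decomposition to singular projective varieties \cite{Dr, HP}.

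The present article proves the conjecture for arbitrary singular foliations.

The main result is Theorem \ref{main}, in Section \ref{polystable}. It says the following. {\it Let $X$ be smooth in codimension two, and let $\cF$ be a foliation which is a direct sum of $H$--stable sheaves $\cF_i$ satisfying
$$
c_1(\cF_i)\cdot H^{n-1}\,=\,0\qquad\text{and}\qquad \ch_2(\cF_i)\cdot H^{n-2}\,\neq\,0\, .
$$
Then $\cF$ has algebraic leaves.} Consequently, {\it a stable foliation of slope zero on a projective manifold either has algebraic leaves or is a unitary flat vector bundle} (Corollary \ref{stable}). On a simply connected manifold, the only exceptions to algebraicity are rank one foliations generated by a global vector field.

In Section \ref{nonuniruled} we obtain an analogue of Berger's list for singular foliations. Theorem \ref{berger} says that {\it if $\cF$ is polystable of slope zero and its leaves are not covered by rational curves, then its restricted Hermitian--Einstein holonomy is a product of groups ${\rm SU}(r_i)$ and ${\rm Sp}(r_i/2)$ in their standard representations.} The hypothesis on rational curves is needed. Indeed, we show that every stable bundle with $c_1=0$ on a surface pulls back to a stable foliation of slope zero on a suitable projective manifold.

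Both theorems rest on Theorem \ref{bochner}, a Bochner principle for positive currents proved in Section \ref{psef}. One consequence is that {\it a polystable bundle of slope zero on a compact K\"ahler manifold is pseudoeffective if and only if one of its symmetric powers has a nonzero unitary flat subbundle} (Corollary \ref{nonvanishing}).

The closest earlier results are the following. Druel proved the conjecture for foliations of rank at most three which have an integrable complement in $TX$ \cite{Dr}. H\"oring and Peternell proved it, on varieties smooth in codimension two, for singular foliations all of whose reflexive symmetric powers are stable \cite{HP}; see \cite{Ga} for the extension of their positivity theorem to klt varieties. Their hypothesis amounts to asking that the holonomy be special linear or symplectic. It is used to show that $\cF^*$ is not pseudoeffective, which is false for other groups, such as ${\rm SO}(r)$. For the tangent sheaf of a variety with trivial canonical class, the other groups are excluded by Ricci flat metrics and Berger's theorem \cite{GGK}. The examples of Section \ref{nonuniruled} show that they cannot be excluded for singular foliations. Corollary \ref{nonvanishing} extends to all ranks the polystable case of Nakayama's theorem on rank two bundles \cite[Chapter IV, Theorem 4.8]{Na}. A Bochner principle for pseudoeffective line subsheaves of tensor bundles was proved in \cite{CDP}.

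Our starting point is the method used by Biswas and Dumitrescu for $\GL_2(\C)$--geometries \cite{BD}. They encode a $G$--structure by tensors built from $\End(TX)$. These tensors are parallel for an Einstein metric, so the $G$--structure and the holonomy constrain each other. We apply this idea to $\End(\cF)$, and in the reverse direction: the holonomy gives a $G$--structure along the leaves. The group $G$ is a simple substitute for the algebraic holonomy group of \cite{BK}. Except in the special linear and symplectic cases, the $G$--structure has canonical geodesics in the directions of highest weight vectors. Theorem \ref{bochner} forces these geodesics to be rational curves. The use of highest weight cones, and the computation with the second fundamental form in Lemma \ref{dichotomy}, come from Hwang and Mok \cite{HM1, HM2}. Leafwise holomorphic connections were used in rank three in \cite{Dr}.

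Section \ref{questions} lists what remains open, notably the case of semistable foliations that are not polystable.

\section{Foliations and $G$--structures along their leaves}\label{framework}

This section fixes the terminology, recalls the algebraicity criteria that we use, and constructs the geodesics of a $G$--structure along the leaves.

Varieties are complex and irreducible. For a vector space or vector bundle $E$, we denote by $\PP(E)$ the space of {\it lines} in $E$, and by $\cO(-1)$ the tautological line bundle. For $Z\subset\PP(E)$, the set of nonzero vectors lying over $Z$ is denoted by $\widehat Z$.

\begin{definition}\label{def}
A {\it foliation} on a normal variety $X$ is a saturated subsheaf $\cF\subset TX$ closed under the Lie bracket. Its leaves are taken in the open set where $X$ is smooth and $\cF$ is a subbundle. The foliation is {\it uniruled} if a general point of $X$ lies on a rational curve tangent to $\cF$.
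\end{definition}

A foliation on a dense open subset extends uniquely to any normal compactification, and rational curves are always understood in a compactification. If the pullback of $\cF$ by a generically finite map has algebraic leaves, or is uniruled, then the same holds for $\cF$.

The following statements are known.

\begin{theorem}\label{known}
Let $\cG$ be a foliation on a projective manifold $M$, and let $A$ be an ample line bundle on $M$.
\begin{enumerate}
\item There is a foliation $\cG_{\rm alg}\subset\cG$ with algebraic leaves, such that every algebraic subvariety tangent to $\cG$ and passing through a very general point is tangent to $\cG_{\rm alg}$ \cite[Section 2]{LPT}.
\item Suppose that there is $c>0$ such that $H^0(M,\,(S^i\cG^*)^{**}\otimes A^j)=0$ whenever $j\geq1$ and $i>cj$. Then $\cG$ has algebraic leaves \cite[Proposition 8.4]{Dr} (see also \cite{Bo, CP}).
\item If $\det\cG^*$ is not pseudoeffective, then $\cG$ is uniruled \cite{BDPP, BM, CP}.
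\end{enumerate}
\end{theorem}

Let $V$ be a complex vector space and $G\subset\GL(V)$ a connected reductive group, with Lie algebra $\fg$. The {\it prolongation} $\fg^{(1)}$ is the kernel of the $G$--equivariant map
$$
\delta\,:\,V^*\otimes\fg\,\longrightarrow\,\bigwedge\nolimits^2V^*\otimes V\, ,\qquad (\delta a)(u,v)\,=\,a(u)v-a(v)u\, .
$$
We view its elements as symmetric bilinear maps $a:V\times V\to V$ with $a(v,\cdot)\in\fg$ for all $v$.

Fix a decomposition of $G$--modules $V=W\oplus W'$ with $W$ irreducible. Let $Z\subset\PP(W)$ be the orbit of the highest weight line. It is smooth and projective, and it spans $\PP(W)$.

\begin{lemma}\label{dichotomy}
At least one of the following holds.
\begin{enumerate}
\item[(a)] We have $a(v,v)\in\C v$ for all $a\in\fg^{(1)}$ and $v\in\widehat Z$.
\item[(b)] We have $Z=\PP(W)$, exactly one simple ideal $\fs$ of $\fg$ acts nontrivially on $W$, and $\fs W'=0$.
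\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $a(v_0,v_0)\notin\C v_0$ for some $a\in\fg^{(1)}$ and $v_0\in\widehat Z$. The map $v\mapsto a(v,v)$ is a vector field on $\widehat Z$, because $a(v,v)\in\fg v\subset T_v\widehat Z$. Its derivative in a direction $w\in T_v\widehat Z$ is $2a(w,v)$, which again lies in $\fg v$. Hence $a(v,v)$ is in the kernel of the second fundamental form of $\widehat Z$ at $v$. So the Gauss map of $Z$ is not an immersion at $[v_0]$. Being equivariant, it has fibers of positive dimension. The Gauss map of a smooth nonlinear projective variety is finite \cite[Chapter I]{Za}. Therefore $Z$ is linear, and $Z=\PP(W)$.

The module $W$ is a tensor product of irreducible modules of the simple ideals of $\fg$, and $\widehat Z$ consists of decomposable tensors. So at most one simple ideal acts nontrivially on $W$. The element $B=a(v_0,\cdot)\in\fg$ does not act on $W$ by a scalar. Thus there is one such ideal $\fs$, and $B$ has a nonzero component in $\fs$. For $w'\in W'$ we have
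$$
Bw'\,=\,a(w',v_0)\,\in\,W'\cap W\,=\,0\, .
$$
The annihilator of $W'$ is an ideal containing $B$, so it contains $\fs$.
\end{proof}

\begin{definition}
Let $\cF$ be a locally free foliation of rank $\dim V$ on a smooth variety $Y$. A {\it $G$--structure along the leaves} is an algebraic reduction $P$ of the frame bundle of $\cF$ to $G$.
\end{definition}

The bundle map $\cF\to TY$ may drop rank on a proper closed subset. Given $P$, set $\cZ=P\times_GZ\subset\PP(\cF)$, and let $p:\cZ\to Y$ be the projection.

\begin{lemma}\label{geodesic}
If {\rm (a)} holds, there is an algebraic homomorphism $\gamma:\cO_{\cZ}(-1)\to T\cZ$ such that $dp\circ\gamma$ is the natural map $\cO_{\cZ}(-1)\to p^*\cF\to p^*TY$.
\end{lemma}

\begin{proof}
Over an affine open subset, $P$ has an algebraic connection $\nabla^0$. Consider the operators
$$
\nabla_\xi\eta\,=\,\nabla^0_\xi\eta+a(\xi)\eta\, ,\qquad \xi,\,\eta\in\cF\, ,
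$$
where $a$ is a section of $\cF^*\otimes{\rm ad}(P)$. Since $\cF$ is closed under the bracket, the torsion $\nabla_\xi\eta-\nabla_\eta\xi-[\xi,\eta]$ is a section of $\bigwedge^2\cF^*\otimes\cF$. Adding $a$ changes it by $\delta a$.

As $G$ is reductive, the image of $\delta$ has a $G$--invariant complement $C$. We can choose $a$ so that the torsion lies in $P\times_GC$. Two operators normalized in this way, coming from any two choices of $\nabla^0$, differ by a section of $P\times_G\fg^{(1)}$.

For a normalized $\nabla$ and $v\in\widehat\cZ$, let $\gamma(v)$ be the $\nabla$--horizontal lift of $v$ at the point $[v]\in\PP(\cF)$. It is tangent to $\cZ$, because $\nabla$ preserves $P$, and it is linear in $v$ on each line. Replacing $\nabla$ by $\nabla+a$ changes $\gamma(v)$ by the vertical vector given by $-a(v,v)$ modulo $\C v$. By (a), this vector vanishes when $a$ takes values in $\fg^{(1)}$. So the locally defined maps $\gamma$ glue.
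\end{proof}

\section{Pseudoeffectivity and Hermitian--Einstein holonomy}\label{psef}

Let $(S,\omega)$ be a compact connected K\"ahler manifold of dimension $d$, and let $(E,h)$ be a Hermitian holomorphic vector bundle on $S$ with Chern curvature $R$. We say that $h$ is {\it Hermitian--Einstein of slope zero} if $R\wedge\omega^{d-1}=0$. Such a metric exists exactly when $E$ is polystable of slope zero \cite{Do, UY}. The condition passes to duals, tensor products, parallel subbundles and their quotients. By the classical Bochner principle, holomorphic sections of all these bundles are parallel \cite[Chapter III]{Ko}.

Fix $x\in S$. Let $\fk\subset\End(E_x)$ be the complex span of the Lie algebra of the holonomy group, and let $K\subset\GL(E_x)$ be the connected Lie subgroup with Lie algebra $\fk$. Call a vector $v\in E_x$ {\it contractible} if $0$ lies in the closure of $Kv$.

A line bundle is pseudoeffective if it has a singular Hermitian metric whose curvature current is semipositive. On a projective manifold, this means that its class is a limit of classes of effective $\mathbb Q$--divisors.

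\begin{theorem}\label{bochner}
Let $h$ be Hermitian--Einstein of slope zero, and let $\cZ\subset\PP(E)$ be a compact connected complex submanifold invariant under parallel transport. If every vector of $\widehat\cZ_x$ is contractible, then $\cO_{\cZ}(1)$ is not pseudoeffective.
\end{theorem}

\begin{proof}
Let $p:\cZ\to S$ be the projection and $q$ the dimension of its fibers. The connection splits $T\cZ$ into horizontal and vertical parts. Let $\theta$ be the curvature form of $\cO_\cZ(1)$, whose pullback to $\widehat\cZ$ is $i\partial\bar\partial\log|v|^2$. In a normal frame one sees that $\theta=\theta_h+\theta_v$, without mixed terms. Here $\theta_v$ is the fiberwise Fubini--Study form, and $\theta_h=-i\langle Rv,v\rangle/|v|^2$ is horizontal. By hypothesis, $\theta_h\wedge p^*\omega^{d-1}=0$. Therefore the closed form
$$
\Omega\,=\,p^*\omega^{d-1}\wedge\theta^q
$$
satisfies
\begin{equation}\label{omega}
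\Omega\,=\,p^*\omega^{d-1}\wedge\theta_v^q\,\geq\,0\qquad\text{and}\qquad\theta\wedge\Omega\,=\,0\, .
\end{equation}
The product of a $(1,1)$--form with $\Omega$ is its horizontal trace times a fixed volume form.

Assume that $\cO_\cZ(1)$ is pseudoeffective. Then there is a quasi-plurisubharmonic function $u\leq0$ on $\cZ$, not identically $-\infty$, such that $T=\theta+i\partial\bar\partial u\geq0$. By Stokes' theorem and \eqref{omega}, the positive measure $T\wedge\Omega$ has mass zero. So the horizontal trace of $T$ vanishes, and by positivity
\begin{equation}\label{hor}
T(\zeta,\bar\zeta)\,=\,0
\end{equation}
for every horizontal vector field $\zeta$ of type $(1,0)$.

We first show that $u$ is invariant under parallel transport. In a chart, convolution gives smooth functions $u_\varepsilon$ decreasing to $u$, with $\theta+i\partial\bar\partial u_\varepsilon\geq0$. Put $w=e^u$ and $w_\varepsilon=e^{u_\varepsilon}$. Then
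$$
i\partial\bar\partial(w_\varepsilon^2)\,\geq\,-2w_\varepsilon^2\,\theta+4i\,\partial w_\varepsilon\wedge\bar\partial w_\varepsilon\, .
$$
For a test function $\chi\geq0$ supported in the chart, \eqref{omega} gives
$$
\int w_\varepsilon^2\;i\partial\bar\partial\chi\wedge\Omega\,\geq\,4\int\chi\;i\,\partial w_\varepsilon\wedge\bar\partial w_\varepsilon\wedge\Omega\, .
$$
The functions $w_\varepsilon$ converge boundedly to $w$. So their horizontal derivatives are locally bounded in $L^2$, and by weak lower semicontinuity the same inequality holds for $w$. When we sum over a partition of unity, the left sides add up to zero. Hence the horizontal derivatives of $w$ vanish.

It follows that the flow of the horizontal lift of any vector field on $S$ preserves $u$ almost everywhere. A quasi-plurisubharmonic function is equal at each point to its essential upper limit. So these flows preserve $u$ everywhere, which proves the invariance.

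Now consider the plurisubharmonic function $\Psi=u+\log|v|^2$ on $\widehat\cZ$. It is invariant under parallel transport, and $i\partial\bar\partial\Psi$ is the pullback of $T$. Let $\xi$ be a local holomorphic vector field on $S$, and let $\zeta$ be its horizontal lift to $\widehat\cZ$. Since $[\xi,\bar\xi]=0$, we have $[\zeta,\bar\zeta]=\eta-\bar\eta$, where $\eta$ is, up to sign, the vertical $(1,0)$--vector field $v\mapsto R(\xi,\bar\xi)v$. From \eqref{hor} and $\bar\zeta\Psi=0$ we obtain, in the sense of distributions,
$$
0\,=\,\partial\bar\partial\Psi(\zeta,\bar\zeta)\,=\,\zeta\bar\zeta\Psi-[\zeta,\bar\zeta]^{0,1}\Psi\,=\,\bar\eta\Psi\, .
$$
As $\Psi$ is real, $\eta\Psi=0$ too. So $\Psi$ is preserved by the fiberwise transformations $\exp(tR(\xi,\bar\xi))$ for all {\it complex} $t$. As before, this holds almost everywhere and hence everywhere.

By polarization and the Ambrose--Singer theorem, the parallel transports to $x$ of the endomorphisms $R(\xi,\bar\xi)$ span $\fk$. Consequently, the restriction of $\Psi$ to $\widehat\cZ_x$ is $K$--invariant. This restriction is not identically $-\infty$, since otherwise parallel transport would give $u\equiv-\infty$. Take $v\in\widehat\cZ_x$ with $\Psi(v)>-\infty$. Then
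$$
\log|gv|^2\,\geq\,\Psi(gv)\,=\,\Psi(v)\qquad\text{for all }g\in K\, .
$$
So $v$ is not contractible, a contradiction.
\end{proof}

The case $\cZ=\PP(E)$ gives a nonvanishing theorem. In our convention, $E^*$ is called pseudoeffective when $\cO_{\PP(E)}(1)$ is.

\begin{corollary}\label{nonvanishing}
Let $E$ be a polystable vector bundle of slope zero on a compact K\"ahler manifold. Then $E^*$ is pseudoeffective if and only if $S^m(E^*)$ has a nonzero unitary flat subbundle for some $m\geq1$.
\end{corollary}

\begin{proof}
Suppose that such a subbundle exists, and let $\sigma_1,\ldots,\sigma_N$ be a local flat unitary frame of it. The function $\frac1m\log\sum_k|\sigma_k(v)|^2$ on $E$ is globally defined and plurisubharmonic. It gives the required metric on $\cO(1)$.

For the converse, we first check that the restricted holonomy group is compact. After a finite \'etale cover, the closure $\Gamma$ of the holonomy group is connected. The holonomy algebra is an ideal of the Lie algebra of $\Gamma$, hence the sum of a semisimple ideal and a central subspace $\mathfrak z$. For a character $\chi$ of $\Gamma$, the $(1,1)$--form $d\chi(R)$ is closed and has zero trace. So it is harmonic, and up to a constant factor it represents the Chern class of the line bundle associated to $\chi$. By the Ambrose--Singer theorem, a real linear combination of the $d\chi$ vanishes on $\mathfrak z$ exactly when the same combination of Chern classes is zero. This condition is defined over $\mathbb Q$, so $\mathfrak z$ is the Lie algebra of a subtorus of $\Gamma$.

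Thus $K$ is a reductive algebraic group. If $E^*$ is pseudoeffective, Theorem \ref{bochner} provides a vector which is not contractible. Invariant polynomials separate disjoint closed invariant subvarieties, so $S^m(E_x^*)^K\neq0$ for some $m\geq1$. This subspace is stable under the holonomy group, and it defines a unitary flat subbundle.
\end{proof}

We will apply Theorem \ref{bochner} on noncomplete varieties in the following way. A {\it covering family of surfaces} in a smooth variety $Y$ is a smooth projective family $(S_t)$ of connected surfaces in $Y$, over a smooth irreducible base, whose union is dense. Any Zariski open subset of $Y$ containing one $S_t$ inherits such a family.

\begin{corollary}\label{vanishing}
Let $S$ be a member of a covering family of surfaces in $Y$. Let $E$ be a vector bundle on $Y$, and let $\cZ\subset\PP(E)$ be a closed subvariety, smooth over $Y$ with connected fibers. Assume that $E|_S$ and $\cZ|_S$ satisfy the hypotheses of Theorem \ref{bochner}. Then for every line bundle $A$ on $\cZ$ there is $c>0$ such that
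$$
H^0(\cZ,\,\cO(i)\otimes A^j)\,=\,0\qquad\text{for }j\geq1,\ i>cj\, .
$$
\end{corollary}

\begin{proof}
The pseudoeffective cone of $\cZ|_S$ is closed and does not contain $\cO(1)$. This gives a constant $c$ for which the vanishing holds on $\cZ|_S$. For each such pair $(i,j)$, semicontinuity gives the vanishing on $\cZ|_{S_t}$ for general $t$. These subvarieties cover a dense subset of $\cZ$.
\end{proof}

\section{Foliations with polystable tangent sheaf}\label{polystable}

Throughout this section, $X$ is a normal projective variety of dimension $n\geq2$, smooth in codimension two, and $H$ is an ample Cartier divisor. We consider a foliation
$$
\cF\,=\,\cF_1\oplus\cdots\oplus\cF_k
$$
whose summands are $H$--stable of slope zero. The summands are not assumed to be closed under the bracket.

The sheaf $\cF$ is reflexive. So the open set $X^\circ$ where $X$ is smooth and $\cF$ is locally free has a complement of codimension at least three. Chern numbers such as $\ch_2(\cF_i)\cdot H^{n-2}$, where $\ch_2=\frac12c_1^2-c_2$, are computed on general complete intersection surfaces, which lie in $X^\circ$. On a surface, a Hermitian--Einstein bundle of slope zero is flat if and only if $\ch_2=0$, because $-\ch_2$ is a positive multiple of $\|R\|^2_{L^2}$ \cite[Chapter IV]{Ko}.

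Let $V$ be a vector space of dimension ${\rm rank}(\cF)$. The next proposition is where the idea of \cite{BD} enters.

\begin{proposition}\label{reduction}
There exist
\begin{itemize}
\item an open subset $U\subset X^\circ$ whose complement in $X$ has codimension at least three, and a connected finite \'etale cover $\nu:Y\to U$,
\item a connected reductive group $G\subset\GL(V)$, and a $G$--structure $P$ along the leaves of $\cF_Y=\nu^*\cF$,
\item a covering family of surfaces in $Y$, formed by the inverse images of general complete intersections of suitable multiples of $H$,
\end{itemize}
such that the following holds for every member $S$ of the family.
\begin{enumerate}
\item The bundle $\cF_Y|_S$ has a Hermitian--Einstein metric of slope zero, whose Chern connection preserves $P|_S$.
\item The complexified holonomy algebra $\fk$, computed in a frame belonging to $P$, is an ideal of $\fg$.
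\item If $\ch_2(\cF_i)\cdot H^{n-2}\neq0$ for all $i$, then $V^{\fk}=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the finite dimensional algebra
$$
\mathcal A\,=\,H^0(X^\circ,\,\End(\End\cF))\, .
$$
Cut $X$ successively by $n-2$ general members of sufficiently high, very ample multiples of $H$. We obtain a smooth connected surface $\Sigma\subset X^\circ$ with two properties.
\begin{itemize}
\item Each $\cF_i|_\Sigma$ is stable. This is the restriction theorem \cite{MR}; for normal $X$, apply \cite[Theorem 5.2]{La} on a resolution.
\item The restriction map $\mathcal A\to H^0(\Sigma,\End(\End\cF|_\Sigma))$ is bijective. This follows from the Enriques--Severi--Zariski lemma for reflexive sheaves.
\end{itemize}
Both properties persist for the general complete intersection $\Sigma$ of the same multidegree. For each such $\Sigma$, fix a K\"ahler form in $c_1(H|_\Sigma)$ and a Hermitian--Einstein metric on $\cF|_\Sigma$. By the Bochner principle, the elements of $\mathcal A$ restrict exactly to the parallel sections on $\Sigma$. So for $x\in\Sigma$, evaluation identifies $\mathcal A$ with the commutant $\mathcal A_x$ of the holonomy group acting on $\End(\cF_x)$.

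Let $\tau=(\tau_1,\ldots,\tau_N)$ be a basis of $\mathcal A$. At every $x\in X^\circ$, the value $\tau(x)$ determines a $\GL(V)$--orbit in $\End(\End V)^N$. By parallel transport, this orbit is constant along each $\Sigma$. Two general points of $X$ lie on a common $\Sigma$, so one orbit $O$ occurs on a dense subset. Orbits are locally closed, and hence the set $U\subset X^\circ$ where the orbit is $O$ is open. Every $\Sigma$ that meets $U$ is contained in $U$, and we keep only these surfaces. Since $X\setminus U$ misses a complete intersection surface, it has codimension at least three.

Fix $\tau^0\in O$, with stabilizer $G'\subset\GL(V)$. The frames carrying $\tau^0$ to $\tau(x)$ form a principal $G'$--bundle $P'$ on $U$, and the Chern connection on each $\Sigma$ preserves it. Such a frame at $x\in\Sigma$ identifies $G'$ with
$$
\{g\in\GL(\cF_x)\,\mid\,{\rm Ad}(g)\text{ commutes with }\mathcal A_x\}\, .
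$$
The algebra $\mathcal A_x$ is closed under adjoints, and ${\rm Ad}(g)^*={\rm Ad}(g^*)$. So this group is closed under adjoints, and therefore reductive. The subspace $\fk\subset\End(\cF_x)$ is stable under the holonomy group. Thus the orthogonal projection onto $\fk$ belongs to $\mathcal A_x$, and $G'$ normalizes $\fk$. As the holonomy group lies in $G'$, we conclude that $\fk$ is an ideal of the Lie algebra of $G'$.

Let $G$ be the identity component of $G'$, let $Y$ be a connected component of $P'/G$, and let $P$ be the resulting $G$--bundle on $Y$. The surfaces $S=\nu^{-1}(\Sigma)$ are smooth. They are connected, being intersections of $n-2$ ample divisors in the normalization of $X$ in the function field of $Y$. Pulling back the metrics does not change $\fk$, so (1) and (2) hold.

Finally, $V^\fk$ is stable under the holonomy group and defines a flat direct summand of $\cF|_\Sigma$. If it is nonzero, one of its stable summands is isomorphic to some $\cF_i|_\Sigma$. Then $\ch_2(\cF_i)\cdot H^{n-2}=0$. This proves (3).
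\end{proof}

Fix a decomposition of $G$--modules $V=W\oplus W'$ with $W$ irreducible, and set $E=P\times_GW\subset\cF_Y$. The Lie bracket induces an $\cO_Y$--linear map
$$
b\,:\,\bigwedge\nolimits^2E\,\longrightarrow\,\cF_Y/E\, .
$$

\begin{proposition}\label{summand}
Let $S$ be a general member of the family, and assume that $\fk W\neq0$. Then one of the following holds.
\begin{enumerate}
\item[(i)] The foliation $\cF_Y$ is uniruled, and $E\subset(\cF_Y)_{\rm alg}$.
\item[(ii)] There is a decomposition into ideals $\fk=\fs\oplus\fk'$, where $\fs$ is simple and acts transitively on $\PP(W)$, while $\fs W'=0$ and $\fk'W=0$. Along $S$, the map $b$ is parallel and takes values in the subbundle with fiber $(V/W)^\fk$. If $b|_S=0$, then $E$ is a foliation with algebraic leaves.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Z\subset\PP(W)$ be the highest weight orbit. We first observe that every $v\in\widehat Z$ is contractible. Indeed, $v$ is a highest weight vector for some Borel subalgebra, with Cartan subalgebra $\mathfrak t$. The ideal $\fk$ is the sum of a central subspace and some simple ideals of $\fg$. If $\mathfrak t\cap\fk$ annihilated $v$, then $\fk$ would act trivially on $W$. So some element of $\fk$ has $v$ as an eigenvector with nonzero eigenvalue.

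We now treat the two alternatives of Lemma \ref{dichotomy}.

First assume (a). Let $\cZ=P\times_GZ$, and let $M$ be a smooth projective compactification of $\cZ$, with an ample line bundle $A$. The map $\gamma$ of Lemma \ref{geodesic} is nonzero, so it defines a rank one foliation $\mathcal L$ on $M$. Over $\cZ$ there is an injection $\mathcal L^*\hookrightarrow\cO(1)$. Corollary \ref{vanishing} then gives
$$
H^0(M,\,(\mathcal L^*)^{i}\otimes A^j)\,=\,0\qquad\text{for }j\geq1,\ i>cj\, .
$$
Hence $(\mathcal L^*)^i\otimes A$ is not big for $i>c$, and $\mathcal L^*$ is not pseudoeffective. By Theorem \ref{known}(3), the general leaf of $\mathcal L$ is open in a rational curve.

By Lemma \ref{geodesic}, the leaf through a general point $[v]\in\cZ$ projects to a curve tangent to $\cF_Y$, whose direction at $p([v])$ is $v$. So $\cF_Y$ is uniruled. By Theorem \ref{known}(1), a very general $v\in\widehat\cZ$ lies in $(\cF_Y)_{\rm alg}$. Since $\widehat Z$ spans $W$, statement (i) holds.

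Now assume (b), with the simple ideal $\fs$ given there. Set $E^1=E$, and let $E^{j+1}$ be the saturation of $E^j+[E,E^j]$ in $\cF_Y$. This sequence stabilizes at a foliation $\widetilde E$. The bracket induces $\cO_Y$--linear maps
$$
b_j\,:\,E\otimes E^j\,\longrightarrow\,\cF_Y/E^j\, .
$$
Being general, $S$ contains a point $x$ at which all $E^j$ are subbundles of $\cF_Y$ and all $b_j$ have their generic rank.

We claim that each $E^j$ is a subbundle near $S$ and is parallel along $S$. This is clear for $j=1$. If it holds for $j$, then $b_j|_S$ is parallel by the Bochner principle. So $b_j$ has its generic rank at every point of $S$, and its image is a subbundle near $S$, parallel along $S$. The claim for $j+1$ follows. Moreover, $E_x^{j+1}/E_x^j$ is a quotient of the $\fk$--module $W\otimes E^j_x$.

The center of $\fg$ acts on $W$ by scalars, which leaves two possibilities.

Suppose that some element $z\in\fk$ acts on $W$ as the identity. By induction on $j$, the eigenvalues of $z$ on $\widetilde E_x$ are positive integers. So all vectors of $\widetilde E_x$ and of $\det\widetilde E_x$ are contractible. Apply Corollary \ref{vanishing} over the open set where $\widetilde E$ is a subbundle of $\cF_Y$, taking for $A$ the pullback of an ample line bundle on a smooth projective compactification of $Y$. For $\PP(\widetilde E)$, it gives the hypothesis of Theorem \ref{known}(2), so $\widetilde E$ has algebraic leaves. For $\PP(\det\widetilde E)$, it shows as above that $\det\widetilde E^*$ is not pseudoeffective on the compactification. So $\widetilde E$ is uniruled, and (i) holds.

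Otherwise, the central part of $\fk$ acts trivially on $W$. Since $\fk W\neq0$, we get $\fk=\fs\oplus\fk'$ with $\fk'W=0$. The map $b_x$ is $\fk$--equivariant, so its image is annihilated by $\fk'$. The image is also annihilated by $\fs$, because $\fs W'=0$. Hence it lies in $(V/W)^\fk$. If $b_x=0$, then $b=0$ by the choice of $x$, and $E$ is a foliation. All vectors of $W=\widehat Z\cup\{0\}$ are contractible. So Corollary \ref{vanishing}, applied to $\PP(E)$, and Theorem \ref{known}(2) show that $E$ has algebraic leaves. This proves (ii).
\end{proof}

\begin{theorem}\label{main}
Let $X$ be a normal projective variety of dimension $n\geq2$, smooth in codimension two, with an ample Cartier divisor $H$. Let $\cF$ be a foliation on $X$ which is a direct sum of $H$--stable sheaves $\cF_i$ such that
$$
c_1(\cF_i)\cdot H^{n-1}\,=\,0\qquad\text{and}\qquad\ch_2(\cF_i)\cdot H^{n-2}\,\neq\,0\, .
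$$
Then $\cF$ has algebraic leaves.
\end{theorem}

\begin{proof}
Take $Y$, $G$ and $P$ as in Proposition \ref{reduction}. Decompose $V$ into irreducible $G$--modules, and choose $S$ general for all of them. Since $V^\fk=0$, each summand $W$ satisfies $\fk W\neq0$ and $(V/W)^\fk=0$. In both cases of Proposition \ref{summand}, the bundle $P\times_GW$ is therefore contained in $(\cF_Y)_{\rm alg}$. These bundles span $\cF_Y$. So $\cF_Y$ has algebraic leaves, and so does $\cF$.
\end{proof}

\begin{corollary}\label{stable}
With $X$ and $H$ as in Theorem \ref{main}, let $\cF$ be an $H$--stable foliation of slope zero which does not have algebraic leaves.
\begin{enumerate}
\item We have $c_1(\cF)^2\cdot H^{n-2}=c_2(\cF)\cdot H^{n-2}=0$.
\item If $X$ is smooth, then $\cF$ is locally free and unitary flat.
\item If $X$ is smooth and simply connected, then $\cF\simeq\cO_X$.
\end{enumerate}
\end{corollary}

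\begin{proof}
Theorem \ref{main} gives $\ch_2(\cF)\cdot H^{n-2}=0$. So $\cF$ is flat on a general complete intersection surface of high degree, which proves (1).

If $X$ is smooth, the Hodge index theorem gives $c_1(\cF)=0$ in $H^2(X,\mathbb R)$. A stable reflexive sheaf with $c_1=0$ and $c_2\cdot H^{n-2}=0$ is locally free and unitary flat \cite{BS}. This proves (2). If moreover $X$ is simply connected, then $\cF$ is trivial, and stability forces it to have rank one.
\end{proof}

The real Chern classes of a flat bundle vanish. Hence Corollary \ref{stable}(2) contains the conjecture of Pereira and Touzet.

\section{Holonomy of non-uniruled foliations}\label{nonuniruled}

The next result concerns foliations that are not uniruled. Flat summands are now allowed.

\begin{theorem}\label{berger}
Let $X$ and $H$ be as in Theorem \ref{main}. Let $\cF$ be an $H$--polystable foliation of slope zero which is not uniruled. Then there are a finite \'etale cover $\nu:Y\to U$ of an open set whose complement has codimension at least three, and a decomposition
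$$
\nu^*\cF\,=\,E_0\oplus E_1\oplus\cdots\oplus E_l\, ,
$$
with the following properties.
\begin{enumerate}
\item Over a general complete intersection surface of suitable high multidegree, $E_0$ is flat, and the restricted Hermitian--Einstein holonomy group of $\nu^*\cF$ is a product $K_1\times\cdots\times K_l$.
\item The factor $K_i$ acts only on $E_i$. It is ${\rm SU}(r_i)$ or ${\rm Sp}(r_i/2)$ in its standard representation, where $r_i={\rm rank}(E_i)\geq2$.
\item If $K_i={\rm SU}(r_i)$ with $r_i\geq3$, then $E_i$ is a foliation with algebraic leaves.
\end{enumerate}
\end{theorem}

\begin{proof}
Use Proposition \ref{reduction}, and decompose $V$ into irreducible $G$--modules. A summand $W$ satisfies $\fk W=0$ exactly when $P\times_GW$ has vanishing $\ch_2$ on $S$, and this condition does not depend on $S$. Let $E_0$ correspond to the sum of these summands, and let $E_1,\ldots,E_l$ correspond to the other summands $W_1,\ldots,W_l$.

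Since $\cF$ is not uniruled, each $W_i$ falls under Proposition \ref{summand}(ii). Hence $\fk=\fs_1\oplus\cdots\oplus\fs_l$, where $\fs_i$ is simple, acts only on $W_i$, and is transitive on $\PP(W_i)$. Its compact form is then also transitive on $\PP(W_i)$. The classification of transitive actions on spheres and projective spaces \cite[Chapter 7]{Bes} shows that $\fs_i$ is $\mathfrak{sl}(W_i)$ or $\mathfrak{sp}(W_i)$. This gives (1) and (2).

If $\fs_i=\mathfrak{sl}(W_i)$ and $r_i\geq3$, then $\bigwedge^2W_i$ is a nontrivial irreducible module. So the map $b$ of Proposition \ref{summand} vanishes along $S$, and (3) follows.
\end{proof}

Nothing similar holds for uniruled foliations, as the following construction shows.

Let $B$ be a smooth projective surface with an ample divisor $H_B$. Let $N$ be any stable vector bundle of rank $r\geq2$ on $B$ with $c_1(N)=0$. Consider the projective completion $\overline N=\PP(N\oplus\cO_B)$ and the fiber product
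$$
\pi\,:\,X\,=\,\overline N\times_B\overline N\,\longrightarrow\,B\, .
$$
Denote by $D_1$ and $D_2$ the two divisors at infinity. Simultaneous translation in both factors gives a map $\pi^*N\to TX$, which is fiberwise injective outside $D_1\cap D_2$. Its image is therefore a foliation $\cF\simeq\pi^*N$.

For large $m$, the divisor $H=D_1+D_2+m\pi^*H_B$ is ample. Since $c_1(N)=0$, the class $\pi_*(H^{n-1})$ is a positive multiple of $H_B$. To see that $\cF$ is $H$--stable, take a saturated subsheaf $\cG\subset\cF$ of rank $s$, with $0<s<r$, and write
$$
\det\cG\,=\,\cO(-a_1D_1-a_2D_2)\otimes\pi^*L\, .
$$
Then $a_1,a_2\geq0$, and $L$ injects into
$$
\bigwedge\nolimits^sN\otimes S^{a_1}(N^*\oplus\cO_B)\otimes S^{a_2}(N^*\oplus\cO_B)\, .
$$
This bundle is polystable of slope zero, so $L\cdot H_B\leq0$. Thus $\cG$ has negative degree if $a_1+a_2>0$. If $a_1=a_2=0$, then $\cG$ comes from a subsheaf of $N$, and it has negative degree because $N$ is stable.

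For instance, let $B$ be a projective K3 surface and $N=S^{r-1}(TB)$, with $r\geq3$. Then $\cF$ satisfies the hypotheses of Theorem \ref{main}, and its leaves carry an ${\rm SL}_2(\C)$--geometry in the sense of \cite{BD}. The bundle $S^2\cF$ is decomposable, so the theorem of \cite{HP} does not apply to $\cF$.

\section{Related open questions}\label{questions}

Our proofs leave the following questions unanswered.

\textbf{Semistable foliations.}

The reductivity of $G$ comes from polystability, and it is essential in Lemma \ref{geodesic}. We do not know whether {\it $\cF/\cF_{\rm alg}$ is an iterated extension of unitary flat bundles, outside a subset of codimension two, for every semistable foliation $\cF$ of slope zero.}

\textbf{Polystable foliations with a flat summand.}

For polystable $\cF$, Proposition \ref{summand} answers the previous question except in one situation. This is when a summand $E$ has holonomy ${\rm Sp}(r/2)$, including ${\rm Sp}(1)={\rm SU}(2)$, and the bracket maps $\bigwedge^2E$ onto a flat line subbundle of $\cF_Y/E$. It would be enough to show that {\it such a summand is also contained in $(\cF_Y)_{\rm alg}$.}

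\textbf{More general ambient spaces.}

Theorem \ref{bochner} holds on every compact K\"ahler manifold, but Proposition \ref{reduction} uses smooth complete intersection surfaces. We expect that {\it Theorem \ref{main} extends to klt projective varieties, with orbifold Chern classes, and to compact K\"ahler manifolds, with leaves that are open in compact analytic subsets.}

\end{document}
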